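\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\eps{\varepsilon}
\newcommand\ii{\mathrm{i}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}
\newcommand\CA{\mathcal{A}}
\newcommand\CE{\mathcal{E}}
\newcommand\CG{\mathcal{G}}
\newcommand\CH{\mathcal{H}}
\newcommand\CN{\mathcal{N}}
\newcommand\CR{\mathcal{R}}
\newcommand\Cs{$\mathbf{C}^*$}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Random matrices: The sharp Four Moment Theorem}
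\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the error exponent in the Four Moment Theorem of Tao and Vu. Consider two real symmetric, or two complex Hermitian, Wigner matrices, possibly with discrete entries, which match to order $2p$ off the diagonal and to order $q$ on it. We show that the joint laws of any fixed number of eigenvalues, anywhere in the spectrum, are within $n^{o(1)}(n^{1-p}+n^{(1-q)/2})$ in Kolmogorov distance, and that both exponents are optimal. We also obtain level repulsion with the optimal exponent, the optimal rate $n^{-1+o(1)}$ for bulk gap universality without moment matching, and the law of the smallest bulk gap of a symmetric sign matrix.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Wigner matrices and moment matching}

This paper asks how accurately the first few moments of the entries of a random matrix determine the laws of its individual eigenvalues. We work over $\F=\R$ (and write $\beta=1$) or $\F=\C$ (and write $\beta=2$).

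\begin{definition}[Condition \Cs]
A random $n\times n$ Hermitian matrix $M=(\zeta_{ab})$ with entries in $\F$ obeys \emph{Condition} \Cs\ if the $\zeta_{ab}$, $a\le b$, are independent with mean zero and, for a constant $C_0$:
\begin{itemize}
\item[(i)] $\P(|\zeta_{ab}|\ge t^{C_0})\le e^{-t}$ for $t\ge C_0$;
\item[(ii)] $\E\zeta_{aa}^2\ge1/C_0$, and $\E(\Re\, w\zeta_{ab})^2\ge 1/C_0$ for $a<b$ and all $w\in\F$ with $|w|=1$;
\item[(iii)] $\sum_b\E|\zeta_{ab}|^2$ does not depend on $a$, and lies in $[n-C_0,n+C_0]$.
\end{itemize}
\end{definition}

This includes the Wigner Hermitian and Wigner symmetric matrices of \cite{TV}, in particular GUE, GOE and symmetric sign matrices. Variance profiles are allowed. We use the fine-scale normalization $A:=\sqrt n M$, whose eigenvalues $\lambda_1(A)\le\dots\le\lambda_n(A)$ have spacing of order one in the bulk. The gaps are $\delta_i(A):=\lambda_{i+1}(A)-\lambda_i(A)$.

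Two random variables \emph{match to order $r$} if the joint moments of their real and imaginary parts agree up to total degree $r$. Suppose that $M,M'$ have entries of unit variance and match to order four off the diagonal and to order two on it. The Four Moment Theorem \cite{TV} then gives
\begin{equation}\label{tv}
|\E G(\lambda_{i_1}(A),\dots,\lambda_{i_k}(A))-\E G(\lambda_{i_1}(A'),\dots,\lambda_{i_k}(A'))|\le n^{-c_0}
\end{equation}
for bulk indices and for $G$ bounded by $n^{c_0}$ along with five derivatives. Here $c_0>0$ is a small unspecified constant.

\subsection{Previous results}

The bound \eqref{tv} was extended to the edge in \cite{TVedge}, and the fourth moment was shown to be necessary in \cite{TVnec}. Green function versions and further extensions appear in \cite{EYYa,KY,LLM}. Bulk gaps are universal without any matching \cite{EY}. For individual eigenvalues and gaps these works give small polynomial rates.

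The closest work to ours is that of Zhang \cite{Z}. By matching many moments he compared resolvents down to the scale $n^{-1/2+\eps}$ in our units. Combining this with the relaxation estimate of Bourgade \cite{B}, he proved that a bulk gap is within $n^{-1/2+\eps}$ of its Gaussian counterpart in Kolmogorov distance, provided that the entries are supported on sufficiently many points (depending on $\eps$). He conjectured that the rate is $n^{-1+\eps}$, even for two-point distributions.

The scale $n^{-1/2}$ is a natural barrier, since it is the distance by which one entry moves an eigenvalue. It is also the size of the smallest gap of GOE \cite{FTW}. Universality of the smallest bulk gap is known for smooth entries \cite{B} and for complex entries supported on enough points; the real discrete case is conjectured in \cite{Z}. For general discrete entries, the bounds of \cite{NTV,CJMS} on $\P(\delta_i\le x)$ are linear in $x$, whereas one expects $x^{\beta+1}$.

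\subsection{Main theorems}

Call $G:\R^k\to[-1,1]$ \emph{$L$-admissible} if it is Lipschitz with constant at most $n^L$, or is the indicator of an intersection of at most $L$ half-spaces. In all statements, $n$ is sufficiently large in terms of $C_0$ and the fixed parameters.

\begin{theorem}[Sharp moment theorem]\label{main}
Fix integers $p,q\ge2$ and $k,L\ge1$, and $\eps>0$. Let $M,M'$ obey Condition \Cs\ over the same field. Suppose that their off-diagonal entries match to order $2p$ and their diagonal entries match to order $q$. Then for all $1\le i_1<\dots<i_k\le n$ and every $L$-admissible $G$,
\[
|\E G(\lambda_{i_1}(A),\dots,\lambda_{i_k}(A))-\E G(\lambda_{i_1}(A'),\dots,\lambda_{i_k}(A'))|
\le n^{\eps}\bigl(n^{1-p}+n^{(1-q)/2}\bigr).
\]
\end{theorem}

The case $p=q=2$ gives \eqref{tv} with error $n^{-1/2+\eps}$ for $|G|\le1$. It holds throughout the spectrum, and it covers the Kolmogorov distance of eigenvalues and of gaps. If the third moments on the diagonal also agree, the error is $n^{-1+\eps}$. No exponent can be improved, even for one bulk eigenvalue and smooth $G$ (Proposition \ref{sharp}).

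The proof also gives the following estimates at every polynomial scale.

\begin{theorem}[Small ball and level repulsion]\label{repulsion}
Fix $k,D\ge1$ and $\eps>0$, and let $M$ obey Condition \Cs. For all $i_1<\dots<i_k$, unit vectors $a\in\R^k$, $b\in\R$, $1\le i<n$ and $x>0$,
\begin{align}
\P\Bigl(\Bigl|\sum_j a_j\lambda_{i_j}(A)-b\Bigr|\le x\Bigr)&\le n^\eps x+n^{-D},\label{ball}\\
\P(\delta_i(A)\le x)&\le n^\eps x^{\beta+1}+n^{-D}.\label{rep}
\end{align}
\end{theorem}

\begin{remark}
Condition \textbf{C0} of \cite{TV} also allows complex matrices that violate (ii), such as matrices lying between the two symmetry classes. We do not treat those. Our exponents are optimal uniformly in the indices; we do not claim that they are optimal for each edge index.
\end{remark}

\subsection{Applications}

Let $M^G$ denote GOE if $\beta=1$ and GUE if $\beta=2$, with off-diagonal variance one. The next two results assume no moment matching. They prove the strong form of Zhang's conjecture on the rate, and the strong form of his conjecture on the smallest gap in the real case.

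\begin{theorem}[Optimal gap universality]\label{gap}
Fix $k,L\ge1$ and $\eps,\vartheta>0$. Let $M$ obey Condition \Cs; if $\beta=2$, assume that the real and imaginary parts of each entry are independent. Let $\vartheta n\le i_1<\dots<i_k\le(1-\vartheta)n$, and put $\delta:=(\delta_{i_1},\dots,\delta_{i_k})$. If $\Omega\subset\R^k$ is an intersection of at most $L$ half-spaces, then
\[
|\P(\delta(A)\in\Omega)-\P(\delta(A^G)\in\Omega)|\le n^{-1+\eps}.
\]
\end{theorem}

This exponent is also optimal, by Proposition \ref{sharp}.

\begin{corollary}[Smallest gap]\label{smallest}
For $0<\vartheta<1/2$ there is $c(\vartheta)>0$ such that, for real $M$ obeying Condition \Cs\ and each $y>0$,
\[
\P\Bigl(c(\vartheta)\sqrt n\min_{\vartheta n\le i\le(1-\vartheta)n}\delta_i(A)>y\Bigr)\to e^{-y^2}.
\]
\end{corollary}

\subsection{Notation}

We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$, where $C$ may depend on all fixed parameters. Constants implied by $O(\cdot)$ \emph{in an exponent of $n$} are absolute. An event holds \emph{with overwhelming probability} if it fails with probability $O(n^{-D})$ for every $D$; a quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$. A \emph{position} is a pair $e=(a,b)$ with $a\le b$, also viewed as an edge on the vertex set $\{1,\dots,n\}$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The standard basis is $(\mathbf e_a)$, and a \emph{matrix unit} is a matrix $\sqrt n\,\mathbf e_a\mathbf e_b^*$.

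\section{Preliminaries: Tools from probability and random matrix theory}

\subsection{Tools from probability and geometry}

By (i), (ii) and Taylor expansion, there is $c>0$ such that
\begin{equation}\label{char}
|\E \exp(\ii\Re\, w\zeta_{ab})|\le e^{-c|w|^2}\qquad(a<b,\ w\in\F,\ |w|\le c).
\end{equation}

Fix $\kappa>0$, and let $(\xi_e)$ be independent random objects indexed by positions. We say that a Hermitian matrix $Y$ has \emph{size} $\mu\ge n^{-1/2}$ in either of two cases:
\begin{itemize}
\item each $Y_e$ is a mean zero function of $\xi_e$, and $\sum_e\E|Y_e/\sqrt n|^t\ll_t n^{\kappa t}\cdot n\mu^2$ for all $t\ge2$;
\item $Y$ is deterministic, and $\sum_e|Y_e/\sqrt n|\ll n^\kappa\sqrt n\,\mu$.
\end{itemize}

\begin{lemma}[Multilinear moment bound]\label{moment}
Let $Y_1,\dots,Y_r$ have sizes $\mu_1,\dots,\mu_r$. Let $\mathcal B$ be an $r$-linear form with $|\mathcal B(E_1,\dots,E_r)|\le Hn^{-r/2}$ whenever each $E_j$ is a matrix unit at a location where $Y_j$ can be nonzero. Then for each fixed $P$,
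\[
\|\mathcal B(Y_1,\dots,Y_r)\|_{L^P}\ll Hn^{\kappa r}\mu_1\cdots\mu_r.
\]
\end{lemma}

\begin{proof}
The triangle inequality disposes of the deterministic $Y_j$. Expand an even moment. Only terms in which no position occurs exactly once survive; group these by their pattern of coincidences. By H\"older's inequality, a position shared by $t\ge2$ factors $Y_{j_1}/\sqrt n,\dots,Y_{j_t}/\sqrt n$ contributes, after summation, at most
\[
O\Bigl(n^{\kappa t}\prod_u(n\mu_{j_u}^2)^{1/t}\Bigr)\ll n^{\kappa t}\prod_u\sqrt n\,\mu_{j_u}.
\]
Multiplying these bounds gives the claim.
\end{proof}

\begin{theorem}[Volume of tubes \cite{W}]\label{tube}
Let $Z\subset\R^N$ be a real algebraic set of codimension at least $c$, defined by a polynomial of degree at most $N'$. For $0<x\le1$, the points of any unit ball that lie within $x$ of $Z$ form a set of volume $O_{N,N'}(x^c)$.
\end{theorem}

\subsection{Tools from random matrix theory}

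Let $\rho_{sc}$ be the semicircle density, $m_{sc}$ its Stieltjes transform, and $\gamma_i$ its $i/n$-quantile. Put $W:=A/n$ and $\CG(z):=(W-z)^{-1}$. The typical spacing near $\lambda_i(A)$ is
\[
\Delta_i:=\bigl(n/\min(i,n+1-i)\bigr)^{1/3}\in[1,n^{1/3}].
\]

\begin{theorem}[Local law and rigidity \cite{EYY}]\label{local}
Let $M$ obey Condition \Cs, and fix $\kappa>0$. With overwhelming probability, $|\lambda_i(A)-n\gamma_i|\le n^\kappa\Delta_i$ for all $i$, and
\[
|\CG_{ab}(z)-m_{sc}(z)\mathbf 1_{a=b}|\le n^{\kappa}\Bigl(\sqrt{\frac{\Im m_{sc}(z)}{n\Im z}}+\frac1{n\Im z}\Bigr)
\]
for all $a,b$ and all $z$ with $|\Re z|\le5$ and $n^{-1+\kappa}\le\Im z\le10$.
\end{theorem}

In \cite{EYY} the sums in (iii) equal $n$. The general case follows on multiplying $M$ by $1+O(1/n)$.

\begin{theorem}[Gap relaxation {\cite[Corollary 3.3]{B}}; see also {\cite[Section 2]{Z}}]\label{relax}
Let $H$ be as $M$ in Theorem \ref{gap}, with the sums in (iii) equal to $n$, and independent of $M^G$. Fix $\eps,\vartheta>0$, and let $n^{-1/2}\le t<1$. The spectrum of $\sqrt n(e^{-t/2}H+\sqrt{1-e^{-t}}M^G)$ can be coupled with that of a copy of $A^G$ so that, with overwhelming probability, their $i$-th gaps differ by at most $n^\eps/(nt)$ for all $\vartheta n\le i\le(1-\vartheta)n$.
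\end{theorem}

Theorem \ref{relax} is used only for the applications.

\begin{lemma}[Typical matrices]\label{typical}
Let $M$ obey Condition \Cs, and fix $0<\kappa<1/100$ and $D\ge1$. There is a constant $s_0$ such that, with probability at least $1-n^{-D}$, the matrix $A$ is \emph{typical} in the following sense.
\begin{itemize}
\item[(T1)] $|\zeta_{ab}|\le n^\kappa$, $\|A\|\le3n$, and all coordinates of all unit eigenvectors are at most $n^{-1/2+\kappa}$ in modulus.
\item[(T2)] Every unit interval contains at most $n^\kappa$ eigenvalues, and $|\lambda_j-\lambda_i|\le n^\kappa\Delta_i$ whenever $|j-i|\le\log n$.
\item[(T3)] With $z_i:=\lambda_i+\ii n^\kappa\Delta_i$, one has $\sum_j|z_i-\lambda_j|^{-2}\le\Delta_i^{-2}$, and $|(z_i-A)^{-1}_{ab}|\le1/(n\Delta_i)$ for $a\ne b$.
\item[(T4)] Every interval of length $n^{-\kappa}$ contains at most $s_0$ eigenvalues.
\end{itemize}
\end{lemma}

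\begin{proof}
Apply Theorem \ref{local} with $\kappa/10$. At $\Im z=n^{-1+\kappa/2}$ the $\CG_{aa}$ are bounded above and below and the other entries are $o(1)$. So the diagonal resolvent entries $\CG_{bb}-\CG_{ba}\CG_{ab}/\CG_{aa}$ of each $(n-1)\times(n-1)$ principal minor are bounded too. Taking imaginary parts gives the eigenvector bound, for $A$ and for these minors, and the first half of (T2). The rest of (T1) and (T2) follows from (i) and rigidity.

Since $\Delta_i^3\le n$, the point $z_i/n$ is within $O(n^\kappa\Delta_i^{-2})$ of $\pm2$. Hence $\Im m_{sc}(z_i/n)\ll n^{\kappa/2}/\Delta_i$, and the error in the local law at this point is $o(1/\Delta_i)$. This gives (T3), because $\Im z_i\sum_j|z_i-\lambda_j|^{-2}=\frac1n\Im\tr\CG(z_i/n)$.

For (T4) we use an argument with minors in the style of \cite{ESY}. It suffices to consider $O(n^2)$ fixed intervals $J$ of length $\eta=2n^{-\kappa}$. Suppose $J$ contains more than $s_0$ eigenvalues, and let $z$ be its midpoint plus $\ii\eta$. Then $|(z-A)^{-1}_{aa}|\gg1/(n\eta)$ for some $a$. By interlacing, the minor obtained by deleting index $a$ has orthonormal eigenvectors $v_1,\dots,v_{s_0}\in\F^{n-1}$ with eigenvalues in $J$; we choose them as functions of the minor. Let $\zeta$ be the deleted column of $M$ without its diagonal entry. By Schur's formula,
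\[
n\eta\gg\Im\frac1{(z-A)^{-1}_{aa}}\gg\frac n\eta\sum_j|v_j^*\zeta|^2 .
\]
Thus $Y:=(\Re\, v_j^*\zeta)_{j\le s_0}$ obeys $|Y|\ll\eta$. Condition on a minor obeying the eigenvector bound. Then \eqref{char} gives $|\E e^{\ii\theta\cdot Y}|\le e^{-c|\theta|^2}$ for $|\theta|\le1/\eta$, and Esseen's concentration inequality gives $\P(|Y|\ll\eta)\ll\eta^{s_0}$. Take $s_0\ge(D+4)/\kappa$ and sum over $a$ and $J$.
\end{proof}

\section{Overview of argument}

\subsection{Proof strategy}

As in \cite{TV}, we exchange the entries one at a time. The difficulty is that $G$ is rough and that eigenvalues are not smooth where they nearly collide. Cutting off the near collisions loses a power of $n$. We show instead that averaging over the \emph{other} entries removes all singularities, up to an error smaller than any prescribed power of $n$.

Let $\CE$ be a set of positions. For $x=(x_e)_{e\in\CE}$, let $A^x$ be obtained from $A$ by replacing $\zeta_e$ with $x_e$ for $e\in\CE$, keeping the matrix Hermitian over $\F$. Put
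\[
h(x):=\E G(\lambda_{i_1}(A^x),\dots,\lambda_{i_k}(A^x)).
\]

\begin{proposition}[Polynomial dependence on a few entries]\label{poly}
Fix integers $k,L,D\ge1$ and $\eps>0$. Let $M$ obey Condition \Cs, let $|\CE|\le L$, and let $G:\R^k\to[-1,1]$ be $n^L$-Lipschitz. There are coefficients $c_\gamma\ll n^{\eps-|\gamma|/2}$ such that
\[
h(x)=\sum_{|\gamma|\le3D+3}c_\gamma x^\gamma+O(n^{-D})\qquad\text{when }\max_e|x_e|\le e^{\sqrt{\log n}}.
\]
Here $x^\gamma$ denotes a monomial in the real and imaginary parts of the $x_e$.
\end{proposition}

To prove this we resample about $n^{1-2\eps}$ random entries. The relevant eigenvalues are then those of a matrix $T$ of bounded dimension, which is analytic in the perturbation even at collisions (Section \ref{model-sec}). This is the effective Hamiltonian of degenerate perturbation theory; cf.\ \cite{K}.

The main step is to show that the characteristic function of $T$ is tiny at all polynomial frequencies beyond $n^{2\eps}$ (Section \ref{fourier-sec}). For frequencies above $n^{1/2}$, a single entry shifts the phase by more than one, and the linear term alone would require arithmetic information about eigenvectors. We avoid this by differencing the phase several times and using a higher derivative of $T$, which can be computed in the eigenbasis. Such decoupling is familiar from \cite{CTV} and from local limit theorems such as \cite{Ber}. Restricting a multilinear phase one argument at a time is the idea behind the monotonicity of analytic rank \cite{Lov}.

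Section \ref{end-sec} deduces Proposition \ref{poly} and Theorem \ref{repulsion}. In the rest of this section we assume both.

\subsection{High-level proof of Theorem \ref{main}}

For $e\in\CE$, let $\sigma_e$ be a linear combination, with bounded coefficients, of boundedly many laws obeying (i). Put $[\sigma]:=\sum_{|\gamma|\le3D+3}n^{-|\gamma|/2}|\int x^\gamma\,d\sigma|$. Proposition \ref{poly} and the tail bound give
\begin{equation}\label{signed}
\int h\prod_{e\in\CE}d\sigma_e\ll n^\eps\prod_{e\in\CE}[\sigma_e]+n^{-D}.
\end{equation}

The indicator of an intersection of $L$ half-spaces agrees with an $O(n^{D+1})$-Lipschitz function, except within $n^{-D-1}$ of $L$ hyperplanes. So by \eqref{ball} we may assume that $G$ is Lipschitz. Take $D$ large in terms of $p$ and $q$, and exchange the entries of $M$ for those of $M'$ one by one. All intermediate matrices obey Condition \Cs. Let $\sigma$ be the difference of the two laws at the current position.

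On the diagonal, $[\sigma]\ll n^{-(q+1)/2}$. By \eqref{signed}, the diagonal exchanges cost $O(n^{\eps+(1-q)/2})$ in total.

At $(a,b)$ with $a<b$ we have $[\sigma]\ll n^{-p-1/2}$, and we gain a further $n^{-1/2}$ from parity. If $\check\sigma$ is the reflection of $\sigma$ through the origin, then
\[
2\int h\,d\sigma=\int h\,d(\sigma+\check\sigma)+\int(h(x)-h(-x))\,d\sigma(x).
\]
The moments of $\sigma+\check\sigma$ vanish up to degree $2p+1$, so the first term is $O(n^{\eps-p-1})$.

For the second term, conjugate by the diagonal sign matrix that flips coordinate $a$. This shows that $h(-x)$ is the function $h(x)$ of the ensemble in which the other $n-2$ off-diagonal entries of row $a$ are negated. Negate them one at a time. Each step involves a difference $\sigma'$ between a centered law and its reflection, so $[\sigma']\ll n^{-3/2}$. By \eqref{signed} with two positions, the second term is $O(n\cdot n^{\eps}n^{-p-1/2}n^{-3/2})=O(n^{\eps-p-1})$.

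Summing over the $O(n^2)$ positions and decreasing $\eps$ proves the theorem.
\qed

\subsection{High-level proof of the applications}

We extrapolate to $M$ from Gaussian divisible matrices. This plays the role of the reverse heat flow of \cite{EPRSY}, but needs no density. Matching three moments with a Gaussian divisible law goes back to \cite{EYYb}.

Let $\xi$ be one of the independent real components of $M$, with variance $v$. Let $\xi^G$ be the corresponding component of an independent $M^G$, with variance $v_G$. For $t$ between $0$ and a small constant, put
\[
\xi_t:=a_t\omega_t\xi+\sqrt t\,\xi^G,\qquad a_t:=(1-tv_G/v)^{1/2}.
\]
Here $\omega_t$ is independent of everything else and equals $0,1,2$ with probabilities $\frac34u$, $1-u$, $\frac14u$, where $u:=a_t^{-3}-1$. Then $\E\omega_t^2=1$ and $\E\omega_t^3=a_t^{-3}$. So the first three moments of $\xi_t$ do not depend on $t$, and every moment is a smooth function of $t$, with uniform bounds. Call the resulting matrix $M_t$. It obeys Condition \Cs, and $M_0=M$.

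\begin{proof}[Proof of Theorem \ref{gap}]
We may take $\eps$ small. Let $\tau:=n^{-\eps/3}$ and $f(t):=\E G(\delta(A_t))$, where $G$ is Lipschitz and admissible. Take the $r$-th forward difference, with step $\tau$, of the product law of the entries, using the discrete Leibniz rule. In each resulting term, some $j\le r$ positions carry differences of orders $r_e\ge1$ with $\sum r_e=r$, and the other positions carry laws of entries of various $M_{l\tau}$. There are $O(n^{2j})$ such terms. A difference $\sigma_e$ of order $r_e$ has $[\sigma_e]\ll n^{-2}\tau^{r_e}$. So by \eqref{signed}, for any $D$ and sufficiently large fixed $r$,
\begin{equation}\label{extra}
f(0)=\sum_{l=1}^r(-1)^{l+1}\binom rl f(l\tau)+O(n^{-D}).
\end{equation}
By \eqref{ball}, this also holds for $G=\mathbf 1_\Omega$.

Up to a scalar factor $1+O(1/n)$, each $M_{l\tau}$ with $l\ge1$ has the form required in Theorem \ref{relax}, with time comparable to $\tau$. By rigidity the scalar changes bulk gaps by $O(n^{-1+\eps/3})$. Hence $\delta(A_{l\tau})$ can be coupled to lie within $n^{-1+\eps}$ of $\delta(A^G)$ with overwhelming probability. The coefficients in \eqref{extra} sum to one, so
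\begin{equation}\label{sandwich}
\P(\delta(A)\in\Omega)-\P(\delta(A^G)\in\Omega)\ll\P\bigl(\dist(\delta(A^G),\partial\Omega)\le n^{-1+\eps}\bigr)+n^{-D}.
\end{equation}
Apply \eqref{ball} to the right side and decrease $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smallest}]
The statement holds for GOE \cite{FTW,B}. Let $\CN(x)$ and $\CN^G(x)$ count the gaps of $A$ and $A^G$ in the given index range that are at most $x$. Take $x=yn^{-1/2}$ and $\eta=n^{-0.9}$. Summing \eqref{sandwich} over $k$-tuples of indices, with $\Omega=(-\infty,x]^k$, gives
\[
\E\binom{\CN(x)}k-\E\binom{\CN^G(x)}k\ll\E\Bigl[\binom{\CN^G(x+\eta)}k-\binom{\CN^G(x-\eta)}k\Bigr]+o(1).
\]
The proof of \cite[Theorem 1]{FTW} establishes the following. For a bounded interval $J\subset\R_+$, the number of pairs of eigenvalues of $A^G$ whose distance lies in $n^{-1/2}J$ has factorial moments converging to $(c\int_Ju\,du)^k$, with $c$ an absolute constant.

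By Cauchy--Schwarz, with $J$ an arbitrarily short interval around $y$, the right side above is therefore $o(1)$. Also $\E\binom{\CN^G(x)}k\le(cy^2)^k/k!+o(1)$. The Bonferroni inequalities now give $\P(\CN(x)=0)-\P(\CN^G(x)=0)\to0$.
\end{proof}

\section{Isolated clusters have analytic local models}\label{model-sec}

In Sections \ref{model-sec}--\ref{end-sec} we fix the data of Proposition \ref{poly}, with $\eps\le1/20$. Put
\[
L_1:=L+D+1,\qquad d_0:=3L_1.
\]
Choose $\kappa>0$ so small that every factor $n^{O(\kappa d_0)}$ below is at most $n^{\eps/100}$. We condition on a typical $A$, with eigenvalues $\lambda_j$ and orthonormal eigenvectors $u_j\in\F^n$.

\subsection{Choosing the clusters}

Let $\Phi$ be an increasing function, independent of $n$, to be specified in Section \ref{end-sec}. Let $I(i,g)$ be the largest interval of indices containing $i$ in which consecutive eigenvalues differ by less than $g$.

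Start with $g_1=\dots=g_k=n^{-\kappa}/s_0$, and write $s:=\sum_j|I(i_j,g_j)|$. Initially $s\le ks_0$, by (T4). Whenever some $j$ has $|I(i_j,n^\kappa g_j)|\le\Phi(s)$, multiply that $g_j$ by $n^\kappa$ and update $s$. By (T2), while $s$ is bounded this step can occur only if $g_j\le\Delta_{i_j}$. So the process stops after $O(1)$ steps, with $s=O(1)$.

The final intervals $I(i_j,g_j)$ are nested or disjoint. We keep the maximal ones, call them \emph{clusters}, and write them as $I_\alpha=I(i_\alpha,g_\alpha)$. They cover $i_1,\dots,i_k$ and have the following properties.
\begin{itemize}
\item[(C1)] $\sum_\alpha|I_\alpha|\le s=O(1)$, and $n^{-2\kappa}\le g_\alpha\le n^\kappa\Delta_{i_\alpha}\le n^{1/3+\kappa}$.
\item[(C2)] The eigenvalues of $I_\alpha$ span an interval of length at most $sg_\alpha$, at distance at least $g_\alpha$ from the rest of the spectrum.
\item[(C3)] At least $\Phi(s)-s$ eigenvalues belonging to no cluster lie within $n^{2\kappa}g_\alpha$ of every eigenvalue of $I_\alpha$.
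\end{itemize}

\subsection{The local model}

Fix $\alpha$, and write $g=g_\alpha$ and $i=i_\alpha$. Let $U$ be the matrix with columns $u_j$, $j\in I_\alpha$. Let $\Gamma$ be the contour at distance $g/2$ from the interval in (C2); its length is $O(g)$. By (T1) and (T2),
\begin{equation}\label{l1}
\sum_j|z-\lambda_j|^{-1}\le n^{4\kappa}\qquad(z\in\Gamma).
\end{equation}
For a complex matrix $V$, define
\[
\|V\|_*:=\max_{j,l}|u_j^*Vu_l|\le\|V\|,\qquad R_V(z):=(z-A-V)^{-1}.
\]
Put $R:=R_0$ and $\rho:=n^{-5\kappa}$. For $\|V\|_*\le\rho$, set
\[
N:=\frac1{2\pi\ii}\oint_\Gamma U^*R_VU\,dz,\qquad K:=\frac1{2\pi\ii}\oint_\Gamma(z-\lambda_i)U^*R_VU\,dz,
\]
and define $T_\alpha(V):=N^{-1/2}KN^{-1/2}$.

\begin{lemma}[Local model]\label{model}
The map $T_\alpha$ is holomorphic on the ball $\|V\|_*\le\rho$, where $\|T_\alpha(V)-T_\alpha(0)\|\ll\rho$. If $V$ is Hermitian over $\F$, so is $T_\alpha(V)$, and its eigenvalues are $\lambda_j(A+V)-\lambda_i$, $j\in I_\alpha$. For $\|V\|_*\le\rho/2$ and $r\ge1$,
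\begin{equation}\label{cauchy}
\|D^rT_\alpha(V)[V_1,\dots,V_r]\|\ll_r\rho^{-r}\|V_1\|_*\cdots\|V_r\|_*.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{l1}, the entries of $R(VR)^r$ in the eigenbasis are at most $4g^{-2}\rho(\rho n^{4\kappa})^{r-1}$ for $r\ge1$. So the Neumann series for $R_V$ converges on $\Gamma$, and
\[
N=1+O(\rho/g),\qquad K=\Lambda+O(\rho),\qquad\Lambda:=\operatorname{diag}(\lambda_j-\lambda_i)_{j\in I_\alpha}=O(g).
\]
As $\rho/g=o(1)$, this proves the first sentence. Cauchy's estimates give \eqref{cauchy}.

If $V$ is Hermitian, no eigenvalue of $A+tV$, $0\le t\le1$, meets $\Gamma$. So $\Gamma$ encloses exactly the eigenvalues of $A+V$ with indices in $I_\alpha$. Let $P$ be their spectral projection. Then $N=U^*PU$, the columns of $PUN^{-1/2}$ are an orthonormal basis for the range of $P$, and $T_\alpha(V)$ represents $A+V-\lambda_i$ in this basis.
\end{proof}

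Near the edge $g$ can be large, and we need a bound that records this.

\begin{lemma}[Entrywise bound]\label{entry}
Let $B$ be a complex matrix with $\|B\|\le\rho/2$. Let $E_1,\dots,E_r$ be matrix units whose edges form a graph with at least $c\ge1$ connected components (isolated vertices are not counted). Then
\[
\|D^rT_\alpha(B)[E_1,\dots,E_r]\|\ll_r n^{-r/2+O(\kappa r)}g^{1-c}.
\]
\end{lemma}

\begin{proof}
For $z\in\Gamma$ we have $|z-z_i|\ll n^\kappa\Delta_i$ and $|z-\lambda_j|\ge g/2$. Hence $|z_i-\lambda_j|\ll n^\kappa\Delta_ig^{-1}|z-\lambda_j|$, and (T3) gives $\sum_j|z-\lambda_j|^{-2}\ll n^{2\kappa}g^{-2}$. By (T1),
\begin{equation}\label{col}
\|R\mathbf e_a\|,\ \|R^*\mathbf e_a\|\ll n^{-1/2+O(\kappa)}/g.
\end{equation}
Next, by (T1), (T3) and Cauchy--Schwarz,
\[
|R_{ab}(z)-R_{ab}(z_i)|\le n^{-1+2\kappa}\sum_j\frac{|z-z_i|}{|z-\lambda_j||z_i-\lambda_j|}\ll n^{-1+O(\kappa)}/g .
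\]
Together with (T3), (C1) and \eqref{l1}, this gives
\begin{equation}\label{ent}
R_{aa}\ll n^{-1+O(\kappa)},\qquad R_{ab}\ll n^{-1+O(\kappa)}/g\quad(a\ne b).
\end{equation}
Since $\|RB\|\le\rho/g\le1/2$ and $R_B=R+RB(1-RB)^{-1}R$, the bounds \eqref{col} and \eqref{ent} also hold for $R_B$.

The $r$-th derivatives of $N$ and $K$ are sums of contour integrals of products $u_j^*R_BE_1R_B\cdots E_rR_Bu_l$, with the $E$'s in any order. Bound the two ends by \eqref{col} and the $r-1$ inner resolvent entries by \eqref{ent}. At least $c-1$ of the inner entries are off-diagonal. Hence the derivatives of $N$ and of $K/g$ are $O(n^{-r/2+O(\kappa r)}g^{-c})$; when $g<1$, surplus factors of $1/g$ are absorbed in $n^{O(\kappa r)}$. The number of components is subadditive under unions of edge sets. So the chain and product rules give the same bound for $T_\alpha/g$.
\end{proof}

Write $T:=\bigoplus_\alpha T_\alpha$, and set $T(V):=T(0)$ if $\|V\|_*>\rho$. On Hermitian matrices over $\F$, the map $T$ takes values in the space $\CH$ of block diagonal Hermitian matrices over $\F$ with blocks $I_\alpha$. This space has real dimension at most $s^2$.

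\section{Resampling destroys high frequencies}\label{fourier-sec}

\subsection{The resampling}

Give each vertex not incident to $\CE$ an independent uniform color from $\{1,\dots,d_0\}$. Form a set $S$ by including each monochromatic pair $a<b$ independently with probability $p_0:=n^{-1-2\eps}$. Let $(\zeta_e')$ and $(\zeta''_e)$ be independent copies of the entries of $M$. Define Hermitian matrices $V$ and $X$ by
\[
V_e:=\sqrt n(\zeta_e'-\zeta_e)\mathbf 1_{e\in S},\qquad X_e:=\sqrt n(x_e-\zeta_e)\mathbf 1_{e\in\CE},
\]
where $|x_e|\le n^\kappa$. Before conditioning on $A$, the matrix $A+V+X$ has the law of $A^x$.

Given $A$ and the colors, $B:=\E V$ is $-p_0$ times the monochromatic off-diagonal part of $A$. So $\|B\|\le4n^{-2\eps}$. The matrix $V-B$ has size $n^{-\eps}$, and $X$ has size $n^{-1/2}$. By (T1) and Lemma \ref{moment}, with overwhelming probability
\begin{equation}\label{small}
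\|V-B\|_*+\|X\|_*\le n^{-\eps/2}\rho.
\end{equation}

\begin{proposition}[Fourier decay]\label{fourier}
For every $D_1$ there is $\ell=\ell(D_1,\eps,L_1)$ with the following property. If $\Phi(s)-s\ge\ell$, then for all $\Theta\in\CH$ with $n^{2\eps}\le\|\Theta\|_F\le2n^{L_1}$,
\[
\E\bigl[e^{\ii\tr\Theta T(V+X)}\,\big|\,A\bigr]\ll n^{-D_1}.
\]
\end{proposition}

The proof occupies the rest of this section. It is important that $\ell$ does not depend on $s$ except through $D_1$; implied multiplicative constants may do so.

\subsection{Differencing the phase}

Put $H_d:=\max_\alpha\|\Theta_\alpha\|_Fg_\alpha^{1-d}$. Let $d\ge1$ be least with $H_dn^{-(1/2-\eps)d}\le n^{\eps/4}$. By (C1), $d\le d_0$. Write $H:=H_d$ and define $\mu$ by $H\mu^d=n^{\eps/4}$. We claim that
\begin{equation}\label{mu}
n^{-1/2+\eps}\le\mu\le n^{-\eps}.
\end{equation}
The lower bound is immediate. For $d=1$ the upper bound follows from $H_1\gg n^{2\eps}$. For $d\ge2$, minimality and $H_d\ge n^{-1/3-\kappa}H_{d-1}$ give
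\[
\mu^{-d}\ge n^{(1/2-\eps)(d-1)-1/3-\kappa}\ge n^{\eps d},
\]
because $\eps\le1/20$.

Put $m:=n\mu^2\ge n^{2\eps}$ and $p_1:=\mu^2/n\le p_0$. For $1\le v\le d$, form $S_v$ by keeping each edge of $S$ of color $v$ independently with probability $p_1/p_0$. Let $Y_v$ be the Hermitian matrix with entries $\sqrt n(\zeta_e''-\zeta'_e)\mathbf 1_{e\in S_v}$. It has size $\mu$.

Let $\phi(V)$ be the phase $\tr\Theta T(V+X)$, with $T$ replaced by its Taylor polynomial of degree $r_0$ about $B$. By \eqref{cauchy} and \eqref{small}, this changes the expectation by $O(n^{-D_1})$ for a suitable $r_0=r_0(D_1,\eps,L_1)\ge d_0$. Put $V^\omega:=V+\sum_v\omega_vY_v$. Condition on everything except the new entries in $S_1,\dots,S_d$, apply Cauchy--Schwarz once in each of these blocks, and then use Jensen's inequality. This gives
\begin{equation}\label{cs}
|\E e^{\ii\phi(V)}|^{2^d}\le\E e^{\ii\psi},
\end{equation}
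where
\[
\psi:=\sum_{\omega\in\{0,1\}^d}(-1)^{d-|\omega|}\phi(V^\omega)=\int_{[0,1]^d}D^d\phi(V^\omega)[Y_1,\dots,Y_d]\,d\omega.
\]
The integrand equals
\[
\sum_{j=0}^{r_0-d}\frac1{j!}\tr\Theta D^{d+j}T(B)[(V^\omega-B+X)^{\otimes j},Y_1,\dots,Y_d].
\]
Every edge here is monochromatic or joins uncolored vertices, and the edges of $Y_v$ have color $v$. So any choice of one edge from each argument forms a graph with at least $d$ components. Given the colors, $V^\omega-B$ has size $n^{-\eps}$. By Lemmas \ref{moment} and \ref{entry}, the $j$-th term therefore has every $L^P$ norm
\[
\ll H\mu^dn^{O(\kappa d)}\bigl(n^{-\eps+O(\kappa)}\bigr)^j.
\]
This is $O(n^{-\eps/2})$ for $j\ge1$.

In the term $j=0$ we may replace $B$ by $0$ at the same cost. Indeed, apply the Schwarz lemma to $t\mapsto D^dT(tB)[E_1,\dots,E_d]$. The difference between $t=1$ and $t=0$ obeys the bound of Lemma \ref{entry} with an extra factor $O(\|B\|/\rho)=O(n^{-\eps})$. We conclude that, for every fixed $P$,
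\begin{equation}\label{split}
\psi=\CA(Y_1,\dots,Y_d)+\CR,\qquad\CA:=\tr\Theta D^dT(0),\qquad\|\CR\|_{L^P}\ll n^{-\eps/2}.
\end{equation}

For later use we record one more consequence of Lemmas \ref{moment} and \ref{entry}. If $Z_v$ has size $\mu_v$ and is supported on pairs of color $v$, then with overwhelming probability
\begin{equation}\label{Abound}
\CA(Z_1,\dots,Z_d)\ll n^{\eps/4+O(\kappa d)}\prod_v(\mu_v/\mu).
\end{equation}
In particular, if one argument has size $n^{-1/2}$ and the others have size $\mu$, this is $O(n^{-\eps/2})$ by \eqref{mu}.

\subsection{The leading term has large rank}

Let $\ell_0=\ell_0(D_1,\eps,L_1)$ be a large integer to be chosen, and put $\ell:=d_0\ell_0$. Let $\alpha$ attain the maximum defining $H$. Choose $j,j'\in I_\alpha$ with $|\Theta_{j'j}|\gg\|\Theta_\alpha\|_F$, and $w\in\F$ with $|w|=1$ and $w\Theta_{j'j}=|\Theta_{j'j}|$. Among the eigenvalues in (C3), choose distinct indices $j_{v,l}$ for $1\le v<d$ and $1\le l\le\ell_0$. Put $j_{0,l}:=j$ and $j_{d,l}:=j'$. With $w_1:=w$ and $w_v:=1$ for $v>1$, define
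\[
f_{v,l}:=w_vu_{j_{v-1,l}}u_{j_{v,l}}^*+\overline{w_v}\,u_{j_{v,l}}u_{j_{v-1,l}}^*\qquad(1\le v\le d).
\]
Put $\nu:=n^{-3\kappa}\mu$.

\begin{lemma}\label{diag}
One has $\nu^d\CA(f_{1,l_1},\dots,f_{d,l_d})=\sigma_{l_1}\mathbf 1_{l_1=\dots=l_d}$, where $|\sigma_l|\ge n^{\eps/5}$ for all $l$.
\end{lemma}

\begin{proof}
We need the coefficient of $t_1\cdots t_d$ in $T(\sum_vt_vf_{v,l_v})$, so we discard multiples of any $t_v^2$. In the eigenbasis, $f_{v,l}$ is an edge from $j_{v-1,l}$ to $j_{v,l}$. The Neumann series writes the entries of $N$ and $K$, for each cluster, as sums over walks that start and end in that cluster. A nontrivial such walk without repeated edges must traverse all $d$ edges, from $j$ to $j'$ or back. It exists only if all $l_v$ equal some $l$.

In that case, for the cluster $\alpha$, we have $N=1+t_1\cdots t_dN'$ and $K=\Lambda+t_1\cdots t_dK'$. The desired coefficient is $K'-\frac12(N'\Lambda+\Lambda N')$. Put $h_l(z):=\prod_{1\le v<d}(z-\lambda_{j_{v,l}})^{-1}$. The walk from $j$ to $j'$ contributes to the $(j,j')$ entry the amount
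\[
\frac w{2\pi\ii}\oint_\Gamma\frac{z-(\lambda_j+\lambda_{j'})/2}{(z-\lambda_j)(z-\lambda_{j'})}h_l(z)\,dz=\frac w2\bigl(h_l(\lambda_j)+h_l(\lambda_{j'})\bigr).
\]
The reverse walk contributes the complex conjugate to the $(j',j)$ entry. Thus
\[
\sigma_l=\nu^d|\Theta_{j'j}|\bigl(h_l(\lambda_j)+h_l(\lambda_{j'})\bigr).
\]
No pole of $h_l$ lies between $\lambda_j$ and $\lambda_{j'}$, so the two terms have the same sign. By (C3), $|\sigma_l|\gg n^{-O(\kappa d)}H\mu^d$, and the claim follows.
\end{proof}

We now transfer this to the resampled positions. Let $Z_{v,l}$ be the Hermitian matrix with entries $\nu d_0^2p_1^{-1}(f_{v,l})_e\mathbf 1_{e\in S_v}$. By (T1),
\begin{equation}\label{Zsize}
(Z_{v,l})_e/\sqrt n\ll n^{-\kappa}m^{-1/2}.
\end{equation}

\begin{lemma}\label{sample}
With overwhelming probability, $|S_v|\le m$ for all $v$, and for all $l_1,\dots,l_d$,
\begin{equation}\label{sampled}
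\CA(Z_{1,l_1},\dots,Z_{d,l_d})=\sigma_{l_1}\mathbf 1_{l_1=\dots=l_d}+O(n^{-\eps/2}).
\end{equation}
On this event, \eqref{sampled} remains true after deleting any $O(1)$ positions from the $S_v$.
\end{lemma}

\begin{proof}
The first claim is Chernoff's inequality, as $\E|S_v|\le m/2$. Given the colors, let $\bar Z_{v,l}$ be the mean of $Z_{v,l}$. By \eqref{Zsize}, $\bar Z_{v,l}$ has size $\mu$ and $Z_{v,l}-\bar Z_{v,l}$ has size $n^{-1/2}$. So \eqref{Abound} allows us to replace each $Z$ by $\bar Z$.

For a tuple $\vec e=(e_1,\dots,e_d)$ of positions, let $b(\vec e)$ be $\nu^d\CA(f_{1,l_1},\dots,f_{d,l_d})$ with the $v$-th argument restricted to $e_v$ and its transpose. If $\vec e$ has $c$ components, then Lemma \ref{entry}, (T1) and (C1) give
\[
b(\vec e)\ll n^{\eps/4+O(\kappa d)}n^{-2d+(d-c)/3}.
\]
Call $\vec e$ \emph{generic} if it involves $2d$ distinct vertices, none incident to $\CE$. There are $O(n^{d+c})$ tuples with $c$ components, and $O(n^{2d-1})$ non-generic tuples with $d$ components. So the non-generic tuples contribute $O(n^{-1/2})$ to $\sum_{\vec e}b(\vec e)$, which is the quantity in Lemma \ref{diag}. On the other hand,
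\[
\CA(\bar Z_{1,l_1},\dots,\bar Z_{d,l_d})=\sum_{\vec e\text{ generic}}b(\vec e)\prod_vd_0^2\,\mathbf 1_{\text{both ends of }e_v\text{ have color }v}.
\]
Each product on the right has mean one. Recoloring one vertex changes the sum by $O(n^{-1+\eps/4+O(\kappa d)})$. McDiarmid's inequality now proves \eqref{sampled}.

Finally, when $|S_v|\le m$, the matrix $Z_{v,l}$, regarded as deterministic, has size $\mu$, and any $O(1)$ of its entries have size $n^{-1/2}$. The last claim follows from \eqref{Abound}.
\end{proof}

\subsection{Replacement by Gaussians}

In \eqref{cs}, write $e^{\ii\psi}=e^{\ii\CA(Y_1,\dots,Y_d)}e^{\ii\CR}$. Replace $e^{\ii\CR}$ by its Taylor polynomial of a sufficiently large degree, depending on $D_1,\eps,L_1$. By \eqref{split}, the error in the expectation is $O(n^{-2^dD_1})$.

Now condition on colors and sets $S,S_v$ for which Lemma \ref{sample} holds. Then $\CR$ is a polynomial of degree at most $r_0$ in the real and imaginary parts of the $\zeta'_e,\zeta''_e$. By \eqref{cauchy}, the moduli of its coefficients sum to $O(n^{L_1+O(r_0)})$. It therefore suffices to show
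\begin{equation}\label{goal}
\E\,Q\,e^{\ii\CA(Y_1,\dots,Y_d)}\ll n^{-D_2}
\end{equation}
for every monomial $Q$ of bounded degree in these variables. Here $D_2$ is large, but depends only on $D_1,\eps,L_1$.

Let $S_v'$ be $S_v$ without the positions that occur in $Q$, and restrict $Z_{v,l}$ to $S'_v$. Let $\xi_{v,l}$ be independent standard real Gaussians, and put $Z_v:=\sum_l\xi_{v,l}Z_{v,l}$. We replace the $Y_v$ by the $Z_v$ one at a time. Suppose $Y_1,\dots,Y_{v-1}$ have been replaced, and write
\[
\CA_v(\cdot):=\CA(Z_1,\dots,Z_{v-1},\,\cdot\,,Y_{v+1},\dots,Y_d).
\]
For Hermitian $Y$ over $\F$ supported on $S_v$, we have $\CA_v(Y)=\sum_e\Re(c_eY_e/\sqrt n)$, with $c_e\in\F$ independent of the variables in block $v$. Apply \eqref{Abound}, conditioning on the $\xi$'s, which are at most $n^\kappa$ with overwhelming probability. It gives $\max_e|c_e|\ll n^{-\eps/2}$ with overwhelming probability. On this event, integrating over the variables in $S_v'$ and using \eqref{char} bounds the modulus of the conditional mean of $e^{\ii\CA_v(Y_v)}$ by
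\[
\exp\Bigl(-c\sum_{e\in S'_v}|c_e|^2\Bigr)\le\exp\Bigl(-\frac12\sum_l\CA_v(Z_{v,l})^2\Bigr)=\E_{\xi_{v,1},\dots,\xi_{v,\ell_0}}e^{\ii\CA_v(Z_v)}.
\]
The inequality is Cauchy--Schwarz, since $\sum_l\|Z_{v,l}\|_F^2/n=o(1)$ by \eqref{Zsize} and $|S_v|\le m$.

The factor $Q$ does not involve the integrated variables. It becomes $|Q|$ at the first step and is unchanged afterwards. After $d$ steps, the modulus of the left side of \eqref{goal} is at most, up to a negligible error,
\[
\E|Q|\cdot\E e^{\ii\CA(Z_1,\dots,Z_d)}\ll\E\exp\Bigl(-\frac12\sum_l\CA(Z_{1,l},Z_2,\dots,Z_d)^2\Bigr).
\]
By Lemma \ref{sample}, with overwhelming probability
\[
\CA(Z_{1,l},Z_2,\dots,Z_d)=\sigma_l\,\xi_{2,l}\cdots\xi_{d,l}+O(1).
\]
Since $|\sigma_l|\ge n^{\eps/5}$, the exponential is negligible unless $|\xi_{2,l}\cdots\xi_{d,l}|\le n^{-\eps/10}$ for every $l$. These $\ell_0$ events are independent, and each has probability $O(n^{-\eps/(10d)})$; for $d=1$ they are empty. Taking $\ell_0\ge10d_0D_2/\eps$ proves \eqref{goal}, and with it Proposition \ref{fourier}.
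\qed

\section{Local models have smooth laws}\label{end-sec}

Choose an increasing function $\Phi$ with $\Phi(s)\ge s+\ell(D+L_1s^2,\eps,L_1)$. Proposition \ref{fourier} then applies with $D_1=D+L_1s^2$.

By Lemma \ref{model}, whenever $\|V+X\|_*\le\rho$,
\[
G(\lambda_{i_1}(A+V+X),\dots,\lambda_{i_k}(A+V+X))=F(T(V+X)).
\]
Here $F:\CH\to[-1,1]$ applies $G$ to the appropriate ordered eigenvalues of the blocks, shifted by the $\lambda_{i_\alpha}$. It is $O(n^L)$-Lipschitz.

Let $\chi$ be a real Schwartz function on $\CH$ whose Fourier transform equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Put $\chi_\eta(y):=\eta^{-\dim\CH}\chi(y/\eta)$ and $\tilde F:=F*\chi_{n^{-2\eps}}$. We claim that for typical $A$,
\begin{equation}\label{smooth}
\E[F(T(V+X))\mid A]=\E[\tilde F(T(V+X))\mid A]+O(n^{-D}).
\end{equation}

Indeed, $F-F*\chi_{n^{-L_1}}\ll n^{L-L_1}$. The function $\Psi:=\chi_{n^{-L_1}}-\chi_{n^{-2\eps}}$ has bounded Fourier transform, supported where $n^{2\eps}\le\|\Theta\|_F\le2n^{L_1}$. By Fourier inversion and Proposition \ref{fourier},
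\[
\E[\Psi(T(V+X)-y)\mid A]\ll n^{L_1s^2-D_1}=n^{-D}
\]
uniformly in $y$. Integrate this against $F(y)$ over $\|y-T(0)\|_F\le1$. The other $y$ contribute negligibly, because $T-T(0)=O(\rho)$ and $\chi$ decays rapidly. This proves \eqref{smooth}.

\begin{proof}[Proof of Proposition \ref{poly}]
By Lemma \ref{typical}, \eqref{small} and \eqref{smooth}, $h(x)$ is within $O(n^{-D})$ of
\[
\tilde h(x):=\E\bigl[\mathbf 1_{A\text{ typical}}\,\mathbf 1_{\|V\|_*\le\rho/4}\,\tilde F(T(V+X))\bigr].
\]
Only $X$ depends on $x$, and it does so affinely. We have $\nabla^r\tilde F\ll n^{2\eps r}$, and matrix units have $\|\cdot\|_*\le n^{-1/2+2\kappa}$. So \eqref{cauchy} gives
\[
\nabla^r\tilde h(x)\ll_r n^{(-1/2+3\eps)r}\qquad\text{when }\max_e|x_e|\le n^\kappa.
\]
As $\eps\le1/20$, the Taylor polynomial of $\tilde h$ of degree $3D+3$ has error $O(n^{-D})$ in the required range. Its coefficients are $O(n^{3\eps(3D+3)-|\gamma|/2})$. Since $\eps$ is arbitrarily small, the proposition follows.
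\end{proof}

\begin{proof}[Proof of Theorem \ref{repulsion}]
Take $\CE=\emptyset$ and $L=D+1$. We prove the bounds with $O(n^{6\eps})$ in place of $n^\eps$ and $O(n^{-D})$ in place of $n^{-D}$, which suffices. By monotonicity we may assume $2n^{-L}\le x\le n^{-2\eps}$. Choose an $n^L$-Lipschitz $G$ with values in $[0,1]$ that equals $1$ on the event in question and vanishes off the same event with $2x$ in place of $x$.

For \eqref{ball}, take the product of $\sum_ja_j\lambda_{i_j}-b$ over all relabelings of the eigenvalues within each block. This is a nonzero polynomial of bounded degree on $\CH$. The function $F$ is supported within $2x$ of its zero set, which has codimension at least $c=1$.

For \eqref{rep}, use the indices $i$ and $i+1$. If they lie in different clusters, then $F(T(V))=0$ by (C1), (C2) and Lemma \ref{model}. Otherwise $F$ is supported within $2x$ of the zero set of the discriminant of one block. Hermitian matrices over $\F$ with a repeated eigenvalue have codimension $c=\beta+1$.

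In either case, Theorem \ref{tube}, applied to balls of radius $n^{-2\eps}$, and the decay of $\chi$ give $\|\tilde F\|_\infty\ll(n^{2\eps}x)^c$. Now use \eqref{smooth} and average over $A$.
\end{proof}

\appendix

\section{The exponents cannot be improved}

As in \cite{TVnec}, we detect a mismatched moment in a linear statistic and pass to individual eigenvalues by rigidity.

\begin{proposition}\label{sharp}
Let $M$ be GOE, and fix $\eps>0$.
\begin{itemize}
\item[(a)] For $p,q\ge2$ there is a real $M'$ satisfying the hypotheses of Theorem \ref{main} with the following property. For large $n$, some $i\in[n/10,9n/10]$ and some smooth $G$, bounded by $1$ along with five derivatives, satisfy
\[
|\E G(\lambda_i(A))-\E G(\lambda_i(A'))|\ge n^{-\eps}(n^{1-p}+n^{(1-q)/2}).
\]
\item[(b)] Let $M'$ have the diagonal of GOE and uniform signs off the diagonal. For large $n$ and some $i\in[n/10,9n/10]$, the Kolmogorov distance between $\delta_i(A)$ and $\delta_i(A')$ is at least $n^{-1-\eps}$.
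\end{itemize}
\end{proposition}

\begin{proof}
Let $M'$ differ from $M$ either only on the diagonal or only off it. Suppose that the altered entries share a law that matches the Gaussian to order $t-1$ but not to order $t$. Such a law is obtained by adding to the Gaussian density a small multiple of the Legendre polynomial of degree $t$ on $[-1,1]$. In the diagonal case put $\gamma:=t/2-1$. In the off-diagonal case assume $t$ is even and put $\gamma:=t/2-2$. Define
\[
w_n(z):=n^\gamma\bigl(\E\tr(W-z)^{-1}-\E\tr(W'-z)^{-1}\bigr).
\]

Exchange one entry at a time. Let $\CG$ now denote the resolvent with that entry set to zero, and let $E$ be the symmetric $0$--$1$ matrix marking its position. When the entry equals $x$, the trace of the resolvent is
\[
\sum_{j\le t}(-x)^j\tr\bigl((\CG E)^j\CG\bigr)+O(|x|^{t+1}|\Im z|^{-t-2}).
\]
The terms with $j<t$ cancel in the exchange, so $w_n(z)\ll1+|\Im z|^{-t-2}$. Moreover $\tr((\CG E)^t\CG)=t^{-1}\partial_z\tr(\CG E)^t$. By Theorem \ref{local}, $\tr(\CG E)^t$ tends to $m_{sc}^t$ in the diagonal case and to $2m_{sc}^t$ in the other. Hence $w_n(z)\to c\,(m_{sc}^t)'(z)$ for non-real $z$, with $c\ne0$.

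Write $x=2\cos\theta$, so that $\Im m_{sc}(x+\ii0)^t=\pm\sin t\theta$. The Helffer--Sj\"ostrand formula and dominated convergence give, for $f\in C_c^\infty(-1,1)$,
\begin{equation}\label{lin}
n^\gamma\bigl(\E\tr f(W)-\E\tr f(W')\bigr)\to c'\int f'(x)\sin t\theta\,dx,\qquad c'\ne0.
\end{equation}
The functions $1$, $\sin\theta$ and $\sin t\theta$ are linearly independent on $(-1,1)$. So we can choose $f$ with nonzero limit in \eqref{lin} and with $\int f'\rho_{sc}=0$. By rigidity, only indices in $[n/10,9n/10]$ contribute, up to a negligible error.

For (a), take $t=2p+2$ off the diagonal or $t=q+1$ on it, whichever gives the smaller $\gamma$. Let $\varphi$ be a smooth compactly supported function equal to $1$ on $[-1,1]$, and put
\[
G_i(y):=n^{1-2\kappa}\bigl(f(y/n)-f(\gamma_i)\bigr)\varphi\bigl((y-n\gamma_i)/n^\kappa\bigr).
\]
This function and its first five derivatives are $o(1)$. With overwhelming probability, $f(\lambda_i(W))=f(\gamma_i)+n^{-1+2\kappa}G_i(\lambda_i(A))$, and likewise for $W'$. By \eqref{lin}, for some $i$ the expectations of $G_i$ differ by $\gg n^{-\gamma-2\kappa}$. Take $\kappa=\eps/3$.

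For (b), we have $t=4$ and $\gamma=0$. Put $\theta_i:=\E\lambda_i(A)-\E\lambda_i(A')$, which is $O(n^\kappa)$ in the bulk. By Taylor expansion and \eqref{lin}, $|n^{-1}\sum_if'(\gamma_i)\theta_i|\gg1$. On the other hand $\sum_if'(\gamma_i)=O(1)$, because $\int f'\rho_{sc}=0$. So the $\theta_i$ vary by $\gg1$ over the range of indices, and $|\theta_{i+1}-\theta_i|\gg1/n$ for some $i$. This is the difference of the means of the $i$-th gaps. These gaps are $O(n^\kappa)$ with overwhelming probability, so their Kolmogorov distance is $\gg n^{-1-\kappa}$.
\end{proof}

\end{document}
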